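\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\bh}{\mathbf h}
\newcommand{\bv}{\mathbf v}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eff}{\overline{\operatorname{Eff}}}
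\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tam}{Tam}

\title{Rational points on almost homogeneous varieties via weighted orbital integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Batyrev--Manin conjectures on the growth exponent of the number of rational points of bounded height for all smooth projective spherical varieties over number fields. More generally, let a connected linear algebraic group act with a dense orbit on a smooth projective variety. When the stabilizers are connected, we obtain on this orbit the upper bound predicted by Manin, including the power of the logarithm. When in addition the group is solvable, we obtain the matching lower bound. The method compares the number of points with an adelic weighted orbital integral.
\end{abstract}

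\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}
Let $X$ be a smooth projective geometrically connected variety of dimension $n\geq1$ over a number field $F$. Let $L$ be a big line bundle on $X$, with logarithmic height $h_L$ relative to $F$. For $U\subseteq X$ open, put
\[N(U,L,B)=\#\{y\in U(F)\mid h_L(y)\leq\log B\}.\]
Let $\Eff(X)\subseteq\Pic(X)_\R$ be the pseudo-effective cone. Let $a(L)$ be the least $t$ such that $tL+K_X\in\Eff(X)$, and let $b(L)$ be the codimension of the smallest face of $\Eff(X)$ containing $a(L)L+K_X$. Batyrev and Manin \cite{BM90} made the following conjectures for $L$ ample.
\begin{itemize}
\item[(A)] For every $\eps>0$ there is a dense open $U$ with $N(U,L,B)\ll B^{a(L)+\eps}$.
\item[(B)] If $K_X$ is not pseudo-effective, then $a(L)$ is the exact exponent of growth, once $F$ is large enough and $U$ is small enough.
\end{itemize}
In the refined form of their prediction, the order of magnitude is $B^{a(L)}(\log B)^{b(L)-1}$.

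Varieties with a dense orbit of a linear group are a classical test for these conjectures. Asymptotic formulas are known for flag varieties \cite{FMT89}, toric varieties \cite{BT98}, toric bundles over flag varieties \cite{ST99}, compactifications of vector groups \cite{CLT02}, two-sided compactifications of unipotent groups \cite{ShT16}, and wonderful compactifications of semisimple groups \cite{STT07,GMO08}. They are also known for certain quotients by semisimple subgroups \cite{GO11,GTT15}, certain compactifications of the group $ax+b$ \cite{TT12}, and families of spherical varieties of semisimple rank one \cite{BBDG24}. Each proof uses a spectral expansion, an equidistribution theorem or a parametrization adapted to the family. To our knowledge, even (A) was open for general spherical varieties.

If one averages the counting function over $G(F)\backslash G(\A)$, one finds an orbital integral multiplied by the adelic covolume of the stabilizer. This covolume is infinite as soon as the stabilizer has a nontrivial rational character. The trace formula meets the same difficulty and answers it with weighted orbital integrals. One form of the answer is due to Lu \cite{Lu25}, who extended a construction of Chaudouard \cite{Ch17} from nilpotent orbits to all adjoint orbits of inner forms of $\mathrm{GL}_n$. (For the global theory of nilpotent orbits, see now \cite{Ch26}.) In that work, Lusztig--Spaltenstein induction provides finitely many parabolic subgroups $P$ containing the centralizer, and each of them gives a function $R_P$ on the group. The centralizer translates all the $R_P$ by one and the same vector. The volume of the polytope that they span is therefore a function on the orbit, of logarithmic growth.

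Our weight, defined on an arbitrary homogeneous space, resembles this one. Linearized line bundles take the place of the parabolic subgroups, and heights take the place of the functions $R_P$.

\subsection{Main results}
Throughout, $G$ is a connected linear algebraic group over $F$ acting on $X$, and $U\subseteq X$ is a dense open subset such that $G(\overline F)$ is transitive on $U(\overline F)$. We write $A$ for the component group of a stabilizer.

Following Peyre \cite{Pe21}, we record all heights at once by a map $\bh:X(F)\to\fa_X:=\Hom(\Pic(X),\R)$, with $\langle L,\bh(y)\rangle=h_L(y)+O_L(1)$. For $x\in\fa_X$ and $r>0$, put
\[N(x,r)=\#\{y\in U(F)\mid\|\bh(y)-x\|\leq r\}.\]
Call $x$ \emph{admissible} if it is non-negative on every prime divisor contained in $X\setminus U$.

We attach to each $y\in U(F)$ a vector-valued function $R_y$ on $G(\A)$ whose value at $1$ is essentially $\bh(y)$ (Subsection \ref{ss:R}). The stabilizer of $y$ acts on it by translations (Lemma \ref{lem:R}). This gives a weight on the orbit, and the mean value of the counting function is governed by the resulting weighted orbital integral (Theorem \ref{thm:mean}). Estimating that integral leads to the following statement.

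\begin{theorem}[proved in Section \ref{sec:box}]\label{thm:box}
The following estimates are uniform in $x\in\fa_X$.
\begin{enumerate}
\item If $A$ is trivial, then $N(x,1)\ll e^{-\langle K_X,x\rangle}$.
\item If $A$ is nilpotent, then $N(x,1)\ll_\eps e^{-\langle K_X,x\rangle+\eps\|x\|}$ for every $\eps>0$.
\item Suppose that $A$ is trivial, that $U(F)\neq\emptyset$, and that $G$ has no proper parabolic subgroup over $F$. Then there is $r$ such that $N(x,r)\gg e^{-\langle K_X,x\rangle}$ for $x$ admissible.
\item If $G$ is split solvable, there are $r$ and $c$ such that $N(x,r)\gg e^{-\langle K_X,x\rangle}(1+\|x\|)^{-c}$ for $x$ admissible.
\end{enumerate}
\end{theorem}

We then compare these bounds with the conjectures.

\begin{theorem}[proved in Section \ref{sec:compare}]\label{thm:main}
Let $L$ be big, put $a=a(L)$ and $b=b(L)$, and let $U'\subseteq U$ be open and non-empty. The following hold as $B\to\infty$.
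\begin{enumerate}
\item Suppose that $A$ is trivial. Suppose also that $L$ is nef, or that $L$ is proportional to $K_X$, or that finitely many effective classes span $\Eff(X)$. Then
\[N(U,L,B)\ll B^{a}(\log B)^{b-1}.\]
\item If $A$ is nilpotent, then $N(U,L,B)\ll_\eps B^{a+\eps}$ for every $\eps>0$.
\item Suppose that $A$ is trivial, that $U(F)\neq\emptyset$, and that $G$ has no proper parabolic subgroup over $F$ (for instance, $G$ is solvable). Then
\[N(U',L,B)\asymp B^{a}(\log B)^{b-1}.\]
\item If $G$ is split solvable, then $N(U',L,B)\gg B^{a}(\log B)^{-c}$ for some $c$.
\end{enumerate}
\end{theorem}

Recall that $X$ is \emph{spherical} if $G$ is reductive and a Borel subgroup of $G_{\overline F}$ has a dense orbit.

\begin{corollary}\label{cor:sph}
Let $X$ be spherical and let $L$ be big. Then $N(U,L,B)\ll_\eps B^{a(L)+\eps}$. If $G$ is split, then for every non-empty open $U'\subseteq U$,
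\[\lim_{B\to\infty}\frac{\log N(U',L,B)}{\log B}=a(L).\]
In particular, conjectures \textup{(A)} and \textup{(B)} hold for all smooth projective spherical varieties.
\end{corollary}

Point 3 of Theorem \ref{thm:main} applies to every smooth one-sided compactification of a connected solvable group, and to every Bott--Samelson variety. It also gives the exact order of magnitude for split spherical varieties whose generic stabilizer in a Borel subgroup is connected.

Our results have two limits. Unlike the works quoted above, we prove no asymptotic formula. Also, we obtain lower bounds only from subgroups with compact adelic quotient modulo characters. The connectedness hypothesis in point 1, on the other hand, cannot be dropped. Le Rudulier \cite{LR19} showed that the spherical variety $\mathrm{Hilb}^2(\mathbb P^1\times\mathbb P^1)$, of Picard rank $3$, has $\gg B(\log B)^3$ points of anticanonical height at most $B$ in every dense open subset.

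A similar weight appears in \cite{Lu25,Ch17}. Averaging a counting function and unfolding it is the method of \cite{DRS93,EM93}, and its adelic form with Tamagawa numbers is in \cite{BR95,GO11}. The Euler products in Lemma \ref{lem:nu} are of the kind studied in \cite{CLT10}. Lemma \ref{lem:torsors} is the usual d\'evissage for nilpotent extensions, as in \cite{KM04}.

\subsection{Plan of the article}
Section \ref{sec:prelim} fixes the notation and collects facts on line bundles and covers. Section \ref{sec:woi} constructs the weighted orbital integral. Section \ref{sec:box} estimates it and proves Theorem \ref{thm:box}. Section \ref{sec:compare} deduces Theorem \ref{thm:main} and Corollary \ref{cor:sph}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Absolute values $|\cdot|_v$ are normalized so that the product formula holds. At a finite place, $\cO_v$ is the ring of integers and $k_v$ is the residue field, of order $q_v$. Implied constants, and constants written $C$, may depend on $F$, $X$, $G$, the metrics, $\eps$ and the radii. They never depend on $x$ or $B$.

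For a linear algebraic group $I$ over $F$, let $X^*(I)$ be the group of characters defined over $F$, and let $\widehat I$ be the Galois module of all characters. The space $\fa_I=\Hom(X^*(I),\R)$ carries the Haar measure for which $\Hom(X^*(I),\Z)$ has covolume $1$. Define $H_I:I(\A)\to\fa_I$ by $\langle\chi,H_I(\eta)\rangle=\log|\chi(\eta)|_\A$. Put $[I]=I(F)\backslash I(\A)$. The set of locally trivial classes in $H^1(F,I)$ is $\ker^1(F,I)$.

The stabilizer of a point $y$ is $G_y$. The upper bounds are trivial when $U(F)$ is empty. A homogeneous space of a split solvable group always has a rational point \cite[Theorem 15.11]{Bo91}. So we may fix $y_0\in U(F)$, and we take $A=G_{y_0}/G_{y_0}^\circ$. Since $X$ is unirational, $\Pic(X)$ is a lattice and $a(L)>0$.

\begin{lemma}\label{lem:eff}
If $E\in\Pic(X)$ is effective, then $\langle E,\bh(y)\rangle$ is bounded below on $U(F)$.
\end{lemma}
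\begin{proof}
The connected group $G$ acts trivially on $\Pic(X_{\overline F})$. The base locus of $E$ is thus a proper $G$-stable closed subset, and it misses $U$.
\end{proof}

\subsection{Choice of the compactification}

\begin{lemma}
It suffices to prove Theorem \ref{thm:box} when $X\setminus U$ is a normal crossings divisor whose irreducible components are smooth.
\end{lemma}
\begin{proof}
Functorial principalization of the ideal of $X\setminus U$ \cite[Chapter 3]{Kol07} gives a $G$-equivariant morphism $f:X'\to X$. It is an isomorphism over $U$, and $X'\setminus U$ has the required form. Let $E$ run over the exceptional prime divisors. Then
\[\Pic(X')=f^*\Pic(X)\oplus\bigoplus_E\Z E,\qquad K_{X'}=f^*K_X+\sum_Ed_EE,\quad d_E\geq1.\]
Write elements of $\fa_{X'}$ as $x'=(x,(x_E))$, so that $-\langle K_{X'},x'\rangle=-\langle K_X,x\rangle-\sum d_Ex_E$. By Lemma \ref{lem:eff}, the coordinates $x_E$ of the height of a point of $U(F)$ are bounded below. The upper bounds on $X$ follow by summing those on $X'$ over integers $x_E\geq-C$, taking $\eps$ small. For the lower bounds, note that $(x,0)$ is admissible if $x$ is.
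\end{proof}

We assume this form of the boundary until the end of Section \ref{sec:box}. Let $\cD$ be the set of irreducible components of $X\setminus U$ over $F$. For $D\in\cD$, let $F_D$ be the algebraic closure of $F$ in $F(D)$.

\subsection{Linearized line bundles}
Let $\Lambda$ be the group of $G$-linearized line bundles on $X$, and put $\fa=\Hom(\Lambda,\R)$. The group $\Lambda$ contains $X^*(G)$, as the linearizations of the trivial bundle. It contains $K_X$ with its natural linearization. For $D\in\cD$ it contains $\cO(D)$, linearized so that the canonical section $1_D$ is invariant. For $y\in U(F)$ and $\cL\in\Lambda$, the group $G_y$ acts on the fibre $\cL(y)$ by a character $\chi_\cL$.

\begin{lemma}\label{lem:exact}
The group $\Lambda$ is a lattice, and for $y\in U(F)$ the sequences
\[0\to\fa_X\to\fa\to\fa_G\to0,\qquad 0\to\fa_{G_y}\to\fa\to\R^\cD\to0\]
are exact.
\end{lemma}
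\begin{proof}
Two linearizations of a line bundle, on $X$ or on $U$, differ by a character of $G$. Some power of every line bundle on $X$ is linearizable \cite[\S1.3]{MFK94}. This gives the first two assertions.

Linearized line bundles on $U=G/G_y$ correspond to $X^*(G_y)$. By the facts just recalled, some power of each of them extends to an element of $\Lambda$. An element of $\Lambda$ that is equivariantly trivial on $U$ has an invariant rational section, so it is a combination of the $\cO(D)$. These are independent, because invariant rational functions are constant.
\end{proof}

We write $x_\cD=(x_D)_D$ for the image in $\R^\cD$ of $x\in\fa$. The kernel $\fa_{G_y}$ and its Haar measure are determined by the group of linearized line bundles on $U$. They do not depend on $y$, and we denote the kernel by $\fa_U$.

\subsection{Covers with connected stabilizers}\label{ss:covers}
The map $Y_0=G/G_{y_0}^\circ\to U$ is a torsor under $A$. Twisting by $\xi\in H^1(F,A)$ gives a homogeneous space $Y_\xi$ with connected stabilizers, finite \'etale over $U$. A point $y\in U(F)$ lifts to $Y_\xi(F)$ exactly when $\xi$ is the class $\xi(y)$ of its fibre in $Y_0$. It then has at most $|A|$ lifts, each with stabilizer $G_y^\circ$. The same description holds over each $F_v$. The Galois module $\widehat{G_y^\circ}$ is the twist of $\widehat{G_{y_0}^\circ}$ by $\xi(y)$.

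Fix adelic metrics on a basis of $\Lambda$. They induce metrics on all elements of $\Lambda$. Fix a finite set of places $S_0$, containing the infinite places and those dividing $|A|$, outside which all our objects have good reduction. This means the following.
\begin{itemize}
\item $X$, $U$, the boundary and the action of $G$ have smooth models, the boundary having relative normal crossings. The model $\cU$ of $U$ contains $y_0$, and $Y_0\to U$ extends to a torsor under a finite \'etale model of $A$.
\item The models of $G$ and $G_{y_0}^\circ$ are extensions of reductive group schemes by split unipotent ones.
\item The metrics on the basis, on $K_X$ and on the $\cO(D)$ come from linearized models, and $1_D$ cuts out the closure of $D$.
\end{itemize}
Fix also a compact neighbourhood $\Omega=\Omega_{S_0}\times\prod_{v\notin S_0}G(\cO_v)$ of $1$ in $G(\A)$.

\begin{lemma}\label{lem:torsors}
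If $A$ is nilpotent and $S\supseteq S_0$ is finite, at most $C^{|S|}$ classes in $H^1(F,A)$ are unramified outside $S$.
\end{lemma}
\begin{proof}
Let $\Gamma_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$. If $Z$ is the centre of $A$, the fibres of $H^1(\Gamma_S,A)\to H^1(\Gamma_S,A/Z)$ are orbits of $H^1(\Gamma_S,Z)$. By induction we may assume $A$ commutative. By inflation and restriction to a fixed splitting field we may assume it constant. The bound then follows from class field theory.
\end{proof}

\subsection{Special features of solvable groups and spherical varieties}

\begin{lemma}\label{lem:solv}
\leavevmode
\begin{enumerate}
\item If $G$ is solvable or $X$ is spherical, then $A$ is commutative.
\item Let $G$ be split solvable. Then $A$ is a product of groups $\boldsymbol\mu_{m_i}$. Every twist of $Y_0$, over $F$ or over $F_v$, has a rational point. For $y\in U(F)$, the group $G_y^\circ$ is split solvable and $\widehat{G_y^\circ}=X^*(G_y)/\mathrm{torsion}$. The group $G(\A)$ is transitive on $Y_\xi(\A)$.
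\end{enumerate}
\end{lemma}
\begin{proof}
In characteristic $0$ unipotent groups are connected. So a subgroup of a connected solvable group is an extension of a subgroup of the maximal torus by a connected unipotent group. This proves point 1 for solvable groups, and the statements in point 2 on $A$ and $G_y^\circ$. Rational points exist by \cite[Theorem 15.11]{Bo91}. Transitivity follows from the vanishing of $H^1$ for split solvable groups and from Lang's theorem.

Let $X$ be spherical. Over $\overline F$, put $H=G_{y_0}$ and choose a Borel subgroup $P_0$ with $P_0H$ open. Every $P_0hH^\circ$ with $h\in H$ is open in $G$, so all these double cosets coincide. Thus $P_0\cap H$ meets every component of $H$, and $A$ is a quotient of the commutative group $\pi_0(P_0\cap H)$.
\end{proof}

\section{A global weighted orbital integral}\label{sec:woi}

The aim of this section is Theorem \ref{thm:mean}, which expresses the mean number of points with prescribed heights through an integral over $U(\A)$ against a weight.

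\subsection{The function \texorpdfstring{$R_y$}{Ry}}\label{ss:R}
For $y\in U(F)$ and $g\in G(\A)$, define $R_y(g)\in\fa$ by
\[\langle\cL,R_y(g)\rangle=-\sum_v\log\|g_v^{-1}e\|_v,\]
where $e$ is a nonzero rational vector of $\cL(y)$. By the product formula this does not depend on $e$. For $u\in U(\A)$, put
\[h_{D,v}(u_v)=-\log\|1_D(u_v)\|_v,\qquad h_\cD(u)=\Big(\sum_vh_{D,v}(u_v)\Big)_{D\in\cD}\in\R^\cD.\]
Each $h_{D,v}$ is bounded below. For $v\notin S_0$ it is $\log q_v$ times the intersection multiplicity with $D$.

\begin{remark}
Suppose that $G_y$ lies in a parabolic subgroup $P$ and that $\cL$ is pulled back from $G/P$. Up to sign and a bounded error, $\langle\cL,R_y(g)\rangle$ is then a coordinate of the Harish-Chandra function $H_P(g)$. For an adjoint orbit and its Richardson parabolic subgroups, these are the functions $R_P$ of \cite[\S3]{Lu25}, summed over all places.
\end{remark}

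\subsection{Action of the stabilizer}

\begin{lemma}\label{lem:R}
Let $y\in U(F)$ and $g\in G(\A)$.
\begin{enumerate}
\item $R_{\gamma y}(\gamma g)=R_y(g)$ for $\gamma\in G(F)$, and $R_y(1)=\bh(y)+O(1)$.
\item $R_y(g\omega)=R_y(g)+O(1)$, uniformly for $\omega$ in a compact subset of $G(\A)$.
\item $R_y(\eta g)=R_y(g)+H_{G_y}(\eta)$ for $\eta\in G_y(\A)$.
\item The image of $R_y(g)$ in $\R^\cD$ is $h_\cD(g^{-1}y)$. Its image in $\fa_G$ is $H_G(g)+O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Point 1 is the definition. For point 2, the metrics are invariant under $G(\cO_v)$ for $v\notin S_0$. At any single place, a compact subset of $G(F_v)$ changes them by a bounded factor, because $X(F_v)$ is compact. Point 3 holds because $\eta^{-1}e=\chi_\cL(\eta)^{-1}e$. For point 4, take $e=1_D(y)$ and use the invariance of $1_D$. Then take for $e$ the unit section of the trivial bundle.
\end{proof}

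\subsection{Normalization of measures}\label{ss:measures}
Let $I$ be a connected linear algebraic group over $F$, and let $\omega_I$ be a nonzero \emph{right}-invariant form of top degree. We use the Tamagawa measure
\[d\eta=c_I\prod_vL_v(1,\widehat I)\,|\omega_I|_v,\qquad c_I=|\Delta_F|^{-\dim I/2}L^*(1,\widehat I)^{-1}.\]
Here $\Delta_F$ is the discriminant, $L_v=1$ at infinite places, and $L^*$ is the leading coefficient at $s=1$ of the Artin $L$-function. By the product formula, $d\eta$ is left-invariant under $I(F)$. The image under $H_I$ of the measure on $[I]$ is the Haar measure of $\fa_I$ multiplied by the Tamagawa number $\Tam(I)$.

We use the formula of Sansuc, combined with Weil's conjecture (\cite[\S10]{Sa81}, \cite{Ko88}; see also \cite{BR95}):
\begin{equation}\label{eq:tam}
\Tam(I)\,|\ker^1(F,I)|=|\Pic(I)|.
\end{equation}
The three numbers in \eqref{eq:tam} are those of the reductive quotient of $I$, and they are unchanged by inner twisting. The last one is bounded in terms of $\dim I$.

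The metric on $K_X$ defines a finite measure $\tau_v=|\omega|_v/\|\omega\|_v$ on $X(F_v)$, where $\omega$ is any local volume form. For $v\notin S_0$, every residue disc has mass $q_v^{-n}$.

Let $Y=Y_\xi$ have a rational point, with stabilizer $I$. The stabilizers of its other rational points are inner twists of $I$. Let $\tau_{Y,v}$ be the pull-back of $\tau_v$ to $Y(F_v)$, and put
\[\tau_Y=\frac{c_G}{c_I}\prod_v\lambda_v\tau_{Y,v},\qquad\lambda_v=\frac{L_v(1,\widehat G)}{L_v(1,\widehat I)}.\]
The $\lambda_v$ lie between $C^{-1}$ and $C$. The next lemma shows that $\tau_Y$ is a measure on $Y(\A)$.

\begin{lemma}\label{lem:good}
Let $\xi$ be unramified outside $S\supseteq S_0$. For $v\notin S$, let $Y(\cO_v)$ be the preimage of $\cU(\cO_v)$ in $Y(F_v)$. Then the product $\prod_{v\notin S}\lambda_v\tau_{Y,v}(Y(\cO_v))$ converges absolutely, and it is $\asymp1$ uniformly in $S$ and $\xi$.
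\end{lemma}
\begin{proof}
Outside $S$, the variety $Y$ has a model that is finite \'etale over $\cU$, and $Y(\cO_v)$ is its set of integral points. By Lang's theorem, $Y(k_v)$ is a single $G(k_v)$-orbit. Let $I_v$ be a stabilizer over $k_v$. It is connected, and its character module is $\widehat I$. The mass of $Y(\cO_v)$ is $q_v^{-n}|G(k_v)|/|I_v(k_v)|$. The order formula for finite groups of Lie type gives
\[q_v^{-\dim I}|I_v(k_v)|\,L_v(1,\widehat I)=\prod_i(1-\epsilon_iq_v^{-d_i}),\]
with at most $\dim I$ factors, $|\epsilon_i|=1$ and $d_i\geq2$. The same holds for $G$.
\end{proof}

\subsection{Weight}

\begin{definition}
Let $\phi\geq0$ be measurable on $\fa$. For $u\in U(\A)$, the \emph{weight} $\bv_\phi(u)$ is the integral of $\phi$ over the fibre of $\fa\to\R^\cD$ above $h_\cD(u)$, for the Haar measure of $\fa_U$. We also view $\bv_\phi$ as a function on each $Y_\xi(\A)$.
\end{definition}

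By Lemma \ref{lem:R},
\begin{equation}\label{eq:weight}
\bv_\phi(g^{-1}y)=\int_{\fa_U}\phi(R_y(g)+Z)\,dZ.
\end{equation}
Let $\phi_{x,r}$ be the characteristic function of the ball in $\fa$ of centre $x$ and radius $r$. The weight $\bv_{\phi_{x,r}}(u)$ is bounded in terms of $r$, and it vanishes unless $\|h_\cD(u)-x_\cD\|\leq Cr$. Conversely, given $r_1$ there is $r$ such that the weight is at least $1$ whenever $\|h_\cD(u)-x_\cD\|\leq r_1$.

When $A$ is nontrivial, $G_y^\circ$ may have rational characters that $\Lambda$ does not detect. The corresponding weight is then defined by truncation, and it grows like a power of $\|x\|$.

\begin{lemma}\label{lem:log}
Let $y\in U(F)$, $I=G_y^\circ$, $g\in G(\A)$ and $x\in\fa_X$. Consider the set of $\eta\in[I]$ such that
\begin{equation}\label{eq:trunc}
\eta g\in G(F)\Omega\qquad\text{and}\qquad\|R_y(\eta g)-x\|\leq r.
\end{equation}
Its measure is $\ll\Tam(I)(1+\|x\|)^{\dim G}$, uniformly in $y$, $g$ and $x$.
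\end{lemma}
\begin{proof}
Put $I_0=G_{y_0}^\circ$ and work first over $\overline F$. By Chevalley's theorem, $Y_0$ has an ample linearized line bundle. The bundle defined by any character of $I_0$, twisted by a high power of this one, has a section that is nonzero at the base point. That section lies in a finite-dimensional $G$-module, and evaluation at the base point is an eigenvector of $I_0$ in the dual module. We can therefore fix finitely many $G$-modules $V_j$ with eigenvectors $e_j\in V_j$ of $I_0$, whose characters $\chi_j$ generate $\widehat{I_0}$. Each $e_j$ defines a morphism $f_j:Y_0\to\mathbb P(V_j)$.

Write $y=\gamma_0y_0$ with $\gamma_0\in G(E)$, where $E/F$ is finite and the $V_j$ and $e_j$ are defined over $E$. Using maximum norms in fixed bases, put
\[R_j(g)=\frac1{[E:F]}\sum_w\log\|g^{-1}\gamma_0e_j\|_w,\]
where $w$ runs over the places of $E$. For $\eta\in I(\A)$,
\begin{equation}\label{eq:Rj}
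R_j(\eta g)=R_j(g)-\frac1{[E:F]}\log|\chi_j(\gamma_0^{-1}\eta\gamma_0)|_{\A_E}.
\end{equation}

Suppose that \eqref{eq:trunc} holds, with $\eta g\in\gamma\Omega$ and $\gamma\in G(F)$. Up to $O(1)$, the number $R_j(\eta g)$ is the Weil height of $f_j(z)$, where $z=\gamma^{-1}\gamma_0I_0\in Y_0(\overline F)$. The point $z$ lies above $\gamma^{-1}y$, and $\bh(\gamma^{-1}y)=x+O(1)$ by Lemma \ref{lem:R}. An ample bundle on $X$ pulls back to an ample bundle on the normalization of $X$ in $Y_0$. Since $f_j$ is a morphism on $Y_0$, the height of $f_j(z)$ is $O(1+\|x\|)$. So $R_j(\eta g)=O(1+\|x\|)$.

Conjugation by $\gamma_0$ identifies $X^*(I)$ with the fixed lattice in $\widehat{I_0}$ of a subgroup of one finite group, namely the image of $A(\overline F)\rtimes\Gal(\overline F/F)$. Only finitely many lattices occur. Hence $X^*(I)$ has a basis made of bounded combinations of the $\chi_j$. By \eqref{eq:Rj}, if $\eta$ and $\eta'$ both satisfy \eqref{eq:trunc}, the coordinates of $H_I(\eta)-H_I(\eta')$ in this basis are $O(1+\|x\|)$. The lemma follows.
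\end{proof}

\subsection{Global weighted orbital integral}
Let $Y=Y_\xi$ have a rational point. For $z\in Y(F)$ above $y$, we write $R_z=R_y$.

\begin{proposition}\label{prop:unfold}
For $z\in Y(F)$, let $\Phi_z\geq0$ be measurable on $G(\A)$, with $\Phi_{\gamma z}(\gamma g)=\Phi_z(g)$ for $\gamma\in G(F)$. Then
\[\int_{[G]}\sum_{z\in Y(F)}\Phi_z(g)\,e^{\langle K_X,R_z(g)\rangle}\,dg=\sum_{z\in G(F)\backslash Y(F)}\int_{G(\A)z}\int_{[G_z]}\Phi_z(\eta g_u)\,d\eta\,d\tau_Y(u),\]
where $g_u^{-1}z=u$. Each $G(\A)$-orbit occurs at most $|\ker^1(F,G_z)|$ times in the sum on the right.
\end{proposition}
\begin{proof}
Fix $z$, put $I=G_z$, and let $p:G\to Y$ be the map $g\mapsto g^{-1}z$. Transport $\omega_I$ to the fibre $Ig$ by $\eta\mapsto\eta g$. Since $\omega_I$ is right-invariant, this defines a relative form on $G$, invariant under right translations. Dividing $\omega_G$ by it gives a section $\sigma$ of $p^*K_Y$, with $\sigma(gg')=g'^{-1}\sigma(g)$. Thus $\sigma(g)=g^{-1}e$ for a nonzero rational vector $e\in K_Y(z)=K_X(y)$.

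The density $|\sigma(g)|_v$ is $\|g^{-1}e\|_v\,d\tau_{Y,v}$. So for $\Phi\geq0$, integration along the fibres gives
\[\int_{G(F_v)}\Phi(g)\,\|g^{-1}e\|_v^{-1}\,|\omega_G|_v=\int_{G(F_v)z}\int_{I(F_v)}\Phi(\eta g_u)\,|\omega_I|_v\,d\tau_{Y,v}(u).\]
For almost all $v$, the map $G(\cO_v)\to Y(\cO_v)$ is onto, by the theorems of Lang and Hensel. We multiply over all places, using $\prod_v\|g_v^{-1}e\|_v^{-1}=e^{\langle K_X,R_z(g)\rangle}$, and divide on the left by $I(F)$. The result is the contribution of the orbit $G(F)z$. Finally, the $G(F)$-orbits in $Y(F)\cap G(\A)z$ inject into $\ker^1(F,I)$.
\end{proof}

\begin{definition}
For $\phi\geq0$ on $\fa$, put
\[\Theta_Y(\phi)=\int_{[G]}\sum_{z\in Y(F)}\phi(R_z(g))\,e^{\langle K_X,R_z(g)\rangle}\,dg,\qquad J_Y(\phi)=\int_{G(\A)Y(F)}\bv_\phi(u)\,d\tau_Y(u).\]
We call $J_Y$ the \emph{global weighted orbital integral}. We define $\Theta_U$ by the same formula as $\Theta_Y$, whatever $A$ may be.
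\end{definition}

\begin{theorem}\label{thm:mean}
Suppose that $A$ is trivial, so that $Y=U$, or that $G$ is split solvable. Then $\Theta_Y(\phi)\asymp J_Y(\phi)$, uniformly in $\phi$ and $\xi$.
\end{theorem}
\begin{proof}
In both cases $\fa_{G_z}=\fa_U$, with the same measure (Lemma \ref{lem:solv}). Apply Proposition \ref{prop:unfold} to $\Phi_z=\phi\circ R_z$. By point 3 of Lemma \ref{lem:R} and by \eqref{eq:weight}, the inner integral is $\Tam(G_z)\bv_\phi(u)$. The numbers $\Tam(G_z)$ and $|\ker^1(F,G_z)|$ are independent of $z$ in the first case, and equal to $1$ in the second.
\end{proof}

\section{Points with prescribed heights}\label{sec:box}

We now prove Theorem \ref{thm:box}.

\subsection{From the mean value to the count}

\begin{lemma}\label{lem:sandwich}
Let $x\in\fa_X$.
\begin{enumerate}
\item There is $r$ such that $e^{\langle K_X,x\rangle}N(x,1)\ll\Theta_U(\phi_{x,r})$.
\item Suppose that $G$ has no proper parabolic subgroup over $F$. For every $r$ there is $r'$ such that $\Theta_U(\phi_{x,r})\ll e^{\langle K_X,x\rangle}N(x,r')$.
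\end{enumerate}
\end{lemma}
\begin{proof}
If $y$ is counted by $N(x,1)$ and $g\in\Omega$, then $R_y(g)=x+O(1)$ by Lemma \ref{lem:R}. The map $\Omega\to[G]$ has fibres of bounded size, and $\Omega$ has positive measure. This proves point 1.

The image of $x$ in $\fa_G$ is zero. So the integrand of $\Theta_U(\phi_{x,r})$ vanishes unless $H_G(g)=O(1)$. Under the hypothesis of point 2, the map $H_G:[G]\to\fa_G$ is proper \cite[\S5]{Bo63}. We may therefore integrate over a compact subset of $G(\A)$ that does not depend on $x$. On this subset $R_y(g)=\bh(y)+O(1)$, which proves point 2.
\end{proof}

\subsection{Distribution of the boundary heights}
For $v\notin S_0$, let $d_{D,v}$ be the number of places of degree one of $F_D$ above $v$. Let $W_{D,v}\subseteq U(F_v)$ be the set of points that meet $D$ with multiplicity one and meet no other boundary component. In each residue disc, the components through the centre are cut out by coordinates. The Lang--Weil estimate then gives
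\begin{equation}\label{eq:local}
\tau_v(W_{D,v})=\frac{d_{D,v}}{q_v}+O(q_v^{-3/2}),\qquad\tau_v\Big(U(F_v)\setminus\big(\cU(\cO_v)\cup\textstyle\bigcup_DW_{D,v}\big)\Big)=O(q_v^{-2}),
\end{equation}
as well as $\tau_v(\cU(\cO_v))=1+O(q_v^{-1/2})$.

Let $\nu_v$ be the image of $\tau_v/\tau_v(\cU(\cO_v))$ under $(h_{D,v})_D:U(F_v)\to\R^\cD$. For $S\supseteq S_0$ finite, let $\nu^S$ be the convolution of the $\nu_v$ with $v\notin S$. It is well defined, because $\nu_v$ is supported on $(\log q_v)\Z_{\geq0}^\cD$ and has mass $1$ at the origin.

\begin{lemma}\label{lem:nu}
Fix $S$. The function $t\mapsto\nu^S(t+[0,1]^\cD)$ is bounded on $\R^\cD$, and it has a positive limit as $\min_Dt_D\to\infty$.
\end{lemma}
\begin{proof}
Let $\zeta_v$ be the measure on $\R^\cD$ with Laplace transform $\prod_D\prod_{w\mid v}(1-q_w^{-1-s_D})^{-1}$, where $w$ runs over places of $F_D$. By \eqref{eq:local}, the total variation of $\nu_v-\zeta_v$ is $O(q_v^{-3/2})$. The measure $\zeta_v$ has a convolution inverse of bounded total variation. Hence $\nu_v=\zeta_v*(\delta_0+\theta_v)$, where $\theta_v$ has total variation $O(q_v^{-3/2})$.

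It follows that $\nu^S=\zeta^S*\theta^S$, where $\theta^S$ is a finite signed measure. Its total mass is an absolutely convergent product of positive numbers, so it is positive. The measure $\zeta^S$ is the product over $D$ of the measures
\[\sum_{\mathfrak b}(N\mathfrak b)^{-1}\delta_{\log N\mathfrak b},\]
where $\mathfrak b$ runs over the ideals of $F_D$ prime to $S$. The lemma holds for $\zeta^S$, by the asymptotic formula for the number of ideals of bounded norm. It holds for $\nu^S$ by dominated convergence.
\end{proof}

\subsection{Connected situation}

\begin{proof}[Proof of point 1 of Theorem \ref{thm:box}]
By Lemma \ref{lem:sandwich} and Theorem \ref{thm:mean}, it is enough to show that $J_U(\phi_{x,r})\ll1$. The weight is bounded, and it is supported where $h_\cD(u)$ lies in a ball of fixed radius. By Lemma \ref{lem:good}, the image of $\tau_U$ under $h_\cD$ is the convolution of $\nu^{S_0}$ with a finite measure coming from the places in $S_0$. By Lemma \ref{lem:nu}, it gives bounded mass to such balls.
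\end{proof}

\begin{proof}[Proof of point 3 of Theorem \ref{thm:box}]
A flasque resolution \cite[\S3]{CT08} gives a central extension of $G$ by a torus, whose reductive quotient has simply connected derived group and quasi-trivial abelianization. This extension has trivial $\ker^1$. It has no proper parabolic subgroup, and its stabilizers on $U$ are still connected. So we may assume that $\ker^1(F,G)=1$. By Lemma \ref{lem:sandwich} and Theorem \ref{thm:mean}, we must find $r$ such that $J_U(\phi_{x,r})\gg1$ whenever all $x_D\geq0$.

Put $I=G_{y_0}$. By \cite[\S2]{Ko86}, applied to the reductive quotient of $I$, there are a finite abelian group $\mathfrak K$ and pointed maps $\kappa_v:H^1(F_v,I)\to\mathfrak K$ with the following property. A family of local classes, almost all trivial, comes from $H^1(F,I)$ if and only if the sum of its images is zero.

A point $u_v\in U(F_v)$ has a class in $H^1(F_v,I)$, and we write $\kappa_v(u_v)$ for its image. This function is locally constant, and it vanishes at $y_0$. Let $u\in U(\A)$ satisfy $\sum_v\kappa_v(u_v)=0$. Its local classes come from a global class, whose image in $H^1(F,G)$ is locally trivial and hence trivial. That global class is then the class of a point $y\in U(F)$, and $u\in G(\A)y$.

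Let $\mathfrak K'\subseteq\mathfrak K$ be the subgroup generated by the elements that are values of $\kappa_v$ on $U(F_v)$ for infinitely many $v$. We can choose a finite set $S\supseteq S_0$ with two properties.
\begin{itemize}
\item For $v\notin S$, the values of $\kappa_v$ on $U(F_v)$ lie in $\mathfrak K'$.
\item Every element of $\mathfrak K'$ is a value of $\sum_{v\in S}\kappa_v$ on $\prod_{v\in S}U(F_v)$.
\end{itemize}
For the second property, put in $S$, for each generator, $|\mathfrak K|$ new places at which it is attained.

For each $k\in\mathfrak K'$, fix a compact set $W_k\subseteq\prod_{v\in S}U(F_v)$ of positive measure on which $\sum_{v\in S}\kappa_v=-k$. For every $u^S\in U(\A^S)$ there is then $k$ with $W_k\times\{u^S\}\subseteq G(\A)U(F)$. The functions $h_{D,v}$ are bounded on the $W_k$. So for any fixed $t\in\R^\cD$ there is $r$ such that
\[J_U(\phi_{x,r})\gg\nu^S(x_\cD+t+[0,1]^\cD).\]
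Take the coordinates of $t$ large. By Lemma \ref{lem:nu}, the right side is $\gg1$ whenever all $x_D\geq0$.
\end{proof}

\subsection{Nilpotent situation}

\begin{proof}[Proof of point 2 of Theorem \ref{thm:box}]
For $u\in U(\A)$, let $S(u)$ be the union of $S_0$ and the set of $v\notin S_0$ with $u_v\notin\cU(\cO_v)$. Let $y$ be counted by $N(x,1)$, and put $S=S(y)$. The class $\xi(y)$ is unramified outside $S$, and
\begin{equation}\label{eq:S}
\sum_{v\in S\setminus S_0}\log q_v\leq\sum_D\sum_vh_{D,v}(y)+O(1)\ll1+\|x\|.
\end{equation}
For sets $S$ satisfying \eqref{eq:S}, the divisor bound gives $C^{|S|}\ll e^{\eps\|x\|}$.

Let $N_{S,\xi}$ be the number of such $y$ with $S(y)=S$ and $\xi(y)=\xi$. Suppose that it is nonzero, and put $Y=Y_\xi$. For $z\in Y(F)$ above $y$, let $\Phi_z$ be the characteristic function of the set of $g$ such that
\[g\in G(F)\Omega,\qquad\|R_y(g)-x\|\leq r,\qquad S(g^{-1}y)=S.\]
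The group $G(\cO_v)$ preserves $\cU(\cO_v)$. So, as in Lemma \ref{lem:sandwich}, for a suitable fixed $r$ the left side of Proposition \ref{prop:unfold} is $\gg e^{\langle K_X,x\rangle}N_{S,\xi}$. We bound the right side by Lemma \ref{lem:log} and \eqref{eq:tam}. This gives
\[e^{\langle K_X,x\rangle}N_{S,\xi}\ll(1+\|x\|)^{\dim G}\,\tau_Y(W),\]
where $W$ is the set of points of $Y(\A)$ whose image $u$ satisfies $S(u)=S$ and $h_\cD(u)=x_\cD+O(1)$.

Let $I$ be the stabilizer of a point of $Y(F)$. The module $\widehat I$ is split by a number field of bounded degree that is unramified over $F$ outside $S$. By \eqref{eq:S}, the logarithm of the discriminant of this field is $O(1+\|x\|)$. By Artin's induction theorem, a bounded power of $L^*(1,\widehat I)$ is a product of bounded integral powers of residues of Dedekind zeta functions of its subfields. The Brauer--Siegel theorem gives $L^*(1,\widehat I)\ll e^{\eps\|x\|}$, and so $c_G/c_I\ll e^{\eps\|x\|}$.

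For $v\notin S$ we use Lemma \ref{lem:good}. For $v\in S$, the map $Y(F_v)\to U(F_v)$ has fibres of size at most $|A|$. On $W$ we have $\sum_{v\in S}\sum_Dh_{D,v}(u_v)\leq C(1+\|x\|)$. Therefore
\[\tau_Y(W)\ll e^{C\eps\|x\|}\prod_{v\in S\setminus S_0}m_v,\qquad m_v=\int_{U(F_v)\setminus\cU(\cO_v)}e^{-\eps\sum_Dh_{D,v}}\,d\tau_v,\]
where $C$ does not depend on $\eps$. By \eqref{eq:local}, $m_v\ll q_v^{-1-\eps}$.

For each $S$ there are at most $C^{|S|}$ classes $\xi$, by Lemma \ref{lem:torsors}. Summing over $\xi$ and $S$, we obtain
\[e^{\langle K_X,x\rangle}N(x,1)\ll e^{C\eps\|x\|}\prod_{v\notin S_0}(1+m_v).\]
The product converges, and $\eps$ is arbitrary.
\end{proof}

\begin{remark}
Nilpotence enters only through Lemma \ref{lem:torsors}. The proof applies to any $A$ for which the number of classes unramified outside $S$ is $\ll_\eps\prod_{v\in S\setminus S_0}q_v^\eps$.
\end{remark}

\subsection{Split solvable situation}

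\begin{proof}[Proof of point 4 of Theorem \ref{thm:box}]
By point 3 we may assume that the exponent $m$ of $A$ is greater than $1$. Each $y\in U(F)$ has at most $|A|$ lifts to $\coprod_\xi Y_\xi(F)$, so $\sum_\xi\Theta_{Y_\xi}\leq|A|\,\Theta_U$. By Lemma \ref{lem:sandwich} and Theorem \ref{thm:mean}, it is enough to find $r$ such that
\begin{equation}\label{eq:goal}
\sum_\xi J_{Y_\xi}(\phi_{x,r})\gg\prod_D(1+x_D)^{-1}\qquad\text{whenever all }x_D\geq0.
\end{equation}

We use a fixed set of auxiliary primes to produce classes $\xi$ with prescribed localizations. Let $E/F$ be a finite Galois extension containing the $m$-th roots of unity and all the $F_D$. Choose distinct prime numbers $\ell_D$ that are prime to $m$ and unramified in $E$. Let $E'$ be generated over $E$ by their $m$-th roots. By ramification, $\Gal(E'/E)\simeq(\Z/m)^\cD$. Let $S_1\supseteq S_0$ be a finite set containing the places ramified in $E'$ and the places above the $\ell_D$, and large enough that the ring of $S_1$-integers is principal.

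Let $\mathcal P_D$ be the set of places $v\notin S_1$ such that $v$ splits in $E$, the element $\ell_D$ generates $k_v^\times/k_v^{\times m}$, and all the other $\ell_{D'}$ are $m$-th powers in $k_v$. These sets are disjoint. By Chebotarev's theorem they have positive density. Hence, for a large constant $t$, the set $\mathcal P_D(x)$ of $v\in\mathcal P_D$ with $x_D+t\leq\log q_v\leq x_D+t+1$ satisfies
\[\sum_{v\in\mathcal P_D(x)}q_v^{-1}\gg(1+x_D)^{-1}.\]

Fix $\mathbf p=(p_D)\in\prod_D\mathcal P_D(x)$, and put $S=S_1\cup\{p_D\mid D\in\cD\}$. The $S$-units surject onto $\prod_DF_{p_D}^\times/F_{p_D}^{\times m}$. Indeed, all valuations are attained because the ring of $S_1$-integers is principal, and the $\ell_D$ generate the product of the unit classes. Since $A$ is a product of groups $\boldsymbol\mu_{m_i}$, Kummer theory shows that any family of classes in $\prod_DH^1(F_{p_D},A)$ comes from a global class unramified outside $S$.

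By \eqref{eq:local}, $\tau_{p_D}(W_{D,p_D})\gg q_{p_D}^{-1}$ when $t$ is large. The group $H^1(F_{p_D},A)$ has bounded order. So a subset of $W_{D,p_D}$ of measure $\gg q_{p_D}^{-1}$ consists of points having one and the same class. Choose $\xi$, unramified outside $S$, with these localizations. Let $W(\mathbf p)\subseteq Y_\xi(\A)$ be the product of the following local sets.
\begin{itemize}
\item At $p_D$, take the preimage of $W_{D,p_D}$. It has measure $\gg q_{p_D}^{-1}$.
\item At $v\notin S$, take $Y_\xi(\cO_v)$.
\item At $v\in S_1$, take a compact set of positive measure that depends only on the class of $\xi$ in the finite group $H^1(F_v,A)$. Such a set exists by Lemma \ref{lem:solv}.
\end{itemize}

By Lemma \ref{lem:solv}, the constant $c_I$ does not depend on $\xi$, and $G(\A)Y_\xi(F)=Y_\xi(\A)$. By Lemma \ref{lem:good}, $\tau_{Y_\xi}(W(\mathbf p))\gg\prod_Dq_{p_D}^{-1}$. On $W(\mathbf p)$ we have $h_\cD=x_\cD+O(1)$, so the weight is at least $1$ there for a suitable fixed $r$. The tuple $\mathbf p$ can be read off from any point of $W(\mathbf p)$. Hence these sets are disjoint, even when two tuples lead to the same $\xi$. Summing over $\mathbf p$ gives \eqref{eq:goal}.
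\end{proof}

\section{Comparison with the Batyrev--Manin prediction}\label{sec:compare}

We return to an arbitrary smooth projective compactification $X$ of $U$. It remains to sum Theorem \ref{thm:box} over a cone.

\subsection{Reminder from birational geometry}\label{ss:bchm}
Let $L$ be big and nef. In a neighbourhood of $a(L)L+K_X$, the cone $\Eff(X_{\overline F})$ coincides with a cone spanned by finitely many effective classes. This is a consequence of finiteness of models and non-vanishing \cite{BCHM10}; see \cite[\S2]{HTT15}. Averaging over the Galois group gives the same statement for $\Eff(X)$.

\subsection{Supplementary lemmas}
Let $\cC\subseteq\Pic(X)_\R$ be a cone spanned by finitely many nonzero effective classes, with $L$ in its interior. It contains no line, so its dual $\cC^*\subseteq\fa_X$ has non-empty interior. On $\cC^*$ we have $\|x\|\ll\langle L,x\rangle$. Put
\[\cC^*(T)=\{x\in\cC^*\mid\langle L,x\rangle\leq T\}.\]

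\begin{lemma}\label{lem:cone}
Let $t>0$ be such that $E=tL+K_X$ lies in $\cC$. Let $\beta$ be the codimension of the smallest face of $\cC$ containing $E$. For $T\geq1$, the integral $\int_{\cC^*(T)}e^{-\langle K_X,x\rangle}dx$ is $\asymp e^{tT}T^{\beta-1}$ if $\beta\geq1$, and it is $O(e^{tT})$ if $\beta=0$.
\end{lemma}
\begin{proof}
Triangulate $\cC^*$. On a simplicial cone with generators $x_i$ normalized by $\langle L,x_i\rangle=1$, the integral is a constant multiple of
\[\int_{s_i\geq0,\ \sum s_i\leq T}\exp\Big(t\sum_is_i-\sum_i\langle E,x_i\rangle s_i\Big)\,ds.\]
Let $j$ be the number of indices with $\langle E,x_i\rangle=0$. The last integral is $\asymp e^{tT}T^{j-1}$ if $j\geq1$, and $O(e^{tT})$ if $j=0$. The largest value of $j$ is the dimension of the face $\cC^*\cap E^\perp$, which is $\beta$.
\end{proof}

\begin{lemma}\label{lem:sum}
Put $T=\log B$. For some $r$ we have $N(U,L,B)\ll\int_{\cC^*(T+C)}N(x,r)\,dx$. For every $r$ we have $\int_{\cC^*(T-C)}N(x,r)\,dx\ll N(U,L,B)$.
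\end{lemma}
\begin{proof}
By Lemma \ref{lem:eff}, there is $x_0$ such that, for every $y\in U(F)$, the unit ball centred at $\bh(y)+x_0$ lies in $\cC^*$. Take $r=\|x_0\|+1$. Each $y$ counted by $N(U,L,B)$ then contributes at least the volume of the unit ball to the first integral. In the second integral, only points counted by $N(U,L,B)$ contribute, and each contributes a bounded amount.
\end{proof}

\begin{lemma}\label{lem:open}
For $U'\subseteq U$ open and non-empty, $N(U,L,B)\ll N(U',L,CB)$.
\end{lemma}
\begin{proof}
The group $G(F)$ is Zariski dense in $G$, so finitely many translates $\gamma U'$ with $\gamma\in G(F)$ cover $U$. Each $\gamma$ changes $h_L$ by a bounded amount.
\end{proof}

\subsection{Comparison}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For point 1, we choose $\cC$ so that it contains $aL+K_X$ in a smallest face of codimension $b$. If $L$ is nef, this is possible by Subsection \ref{ss:bchm}, since adding effective generators does not change the cone near $aL+K_X$. If $L$ is proportional to $K_X$, then $aL+K_X=0$ and any $\cC$ will do. In the remaining case, take $\cC=\Eff(X)$. Now combine point 1 of Theorem \ref{thm:box} with Lemmas \ref{lem:sum} and \ref{lem:cone}.

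For point 2, the class $(a+\eps)L+K_X$ is big, so we can choose $\cC$ containing it. On $\cC^*(T)$ we have $\|x\|\ll T$. Apply point 2 of Theorem \ref{thm:box}, with an exponent that is small in terms of $\cC$ and $\eps$. The same two lemmas give $N(U,L,B)\ll B^{a+2\eps}$.

For points 3 and 4, let $\cC$ be the cone spanned by the prime divisors contained in $X\setminus U$. Its dual is the set of admissible vectors. If $x$ is admissible, Theorem \ref{thm:box} gives, for every $s>0$, a point $y\in U(F)$ with $\bh(y)=sx+O(1)$. By Lemma \ref{lem:eff}, $x$ is therefore non-negative on all effective classes. Hence $\cC=\Eff(X)$.

In particular, the upper bound in point 3 follows from point 1. The lower bounds for $U$ follow from points 3 and 4 of Theorem \ref{thm:box}, with Lemmas \ref{lem:sum} and \ref{lem:cone}. Lemma \ref{lem:open} transfers them to $U'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sph}]
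By Lemma \ref{lem:solv} the group $A$ is commutative, so point 2 of Theorem \ref{thm:main} gives the upper bound. Let $G$ be split, and let $P_0$ be a Borel subgroup defined over $F$. Its open orbit $U_0\subseteq U$ is defined over $F$. Point 4 of Theorem \ref{thm:main}, applied to $P_0$ and the open subset $U_0\cap U'$, gives the lower bound. Finally, every reductive group splits over a finite extension, and $a(L)$ does not change under extension of the base field.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[BBDG24]{BBDG24} V. Blomer, J. Br\"udern, U. Derenthal and G. Gagliardi. \emph{The Manin--Peyre conjecture for smooth spherical Fano varieties of semisimple rank one}. Forum Math. Sigma 12 (2024).

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon and J. McKernan. \emph{Existence of minimal models for varieties of log general type}. J. Amer. Math. Soc. 23, 405--468 (2010).

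\bibitem[BM90]{BM90} V. Batyrev and Yu. Manin. \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}. Math. Ann. 286, 27--43 (1990).

\bibitem[Bo63]{Bo63} A. Borel. \emph{Some finiteness properties of adele groups over number fields}. Publ. Math. IH\'ES 16, 5--30 (1963).

\bibitem[Bo91]{Bo91} A. Borel. \emph{Linear algebraic groups}. 2nd ed., Springer (1991).

\bibitem[BR95]{BR95} M. Borovoi and Z. Rudnick. \emph{Hardy--Littlewood varieties and semisimple groups}. Invent. Math. 119, 37--66 (1995).

\bibitem[BT98]{BT98} V. Batyrev and Yu. Tschinkel. \emph{Manin's conjecture for toric varieties}. J. Algebraic Geom. 7, 15--53 (1998).

\bibitem[Ch17]{Ch17} P.-H. Chaudouard. \emph{Sur la contribution unipotente dans la formule des traces d'Arthur pour les groupes g\'en\'eraux lin\'eaires}. Israel J. Math. 218, 175--271 (2017).

\bibitem[Ch26]{Ch26} P.-H. Chaudouard. \emph{Les contributions unipotentes dans la formule des traces d'Arthur}. arXiv:2612.35143 (2026).

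\bibitem[CLT02]{CLT02} A. Chambert-Loir and Yu. Tschinkel. \emph{On the distribution of points of bounded height on equivariant compactifications of vector groups}. Invent. Math. 148, 421--452 (2002).

\bibitem[CLT10]{CLT10} A. Chambert-Loir and Yu. Tschinkel. \emph{Igusa integrals and volume asymptotics in analytic and adelic geometry}. Confluentes Math. 2, 351--429 (2010).

\bibitem[CT08]{CT08} J.-L. Colliot-Th\'el\`ene. \emph{R\'esolutions flasques des groupes lin\'eaires connexes}. J. reine angew. Math. 618, 77--133 (2008).

\bibitem[DRS93]{DRS93} W. Duke, Z. Rudnick and P. Sarnak. \emph{Density of integer points on affine homogeneous varieties}. Duke Math. J. 71, 143--179 (1993).

\bibitem[EM93]{EM93} A. Eskin and C. McMullen. \emph{Mixing, counting, and equidistribution in Lie groups}. Duke Math. J. 71, 181--209 (1993).

\bibitem[FMT89]{FMT89} J. Franke, Yu. Manin and Yu. Tschinkel. \emph{Rational points of bounded height on Fano varieties}. Invent. Math. 95, 421--435 (1989).

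\bibitem[GMO08]{GMO08} A. Gorodnik, F. Maucourant and H. Oh. \emph{Manin's and Peyre's conjectures on rational points and adelic mixing}. Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem[GO11]{GO11} A. Gorodnik and H. Oh. \emph{Rational points on homogeneous varieties and equidistribution of adelic periods} (with an appendix by M. Borovoi). Geom. Funct. Anal. 21, 319--392 (2011).

\bibitem[GTT15]{GTT15} A. Gorodnik, R. Takloo-Bighash and Yu. Tschinkel. \emph{Multiple mixing for adele groups and rational points}. Eur. J. Math. 1, 441--461 (2015).

\bibitem[HTT15]{HTT15} B. Hassett, S. Tanimoto and Yu. Tschinkel. \emph{Balanced line bundles and equivariant compactifications of homogeneous spaces}. Int. Math. Res. Not., 6375--6410 (2015).

\bibitem[KM04]{KM04} J. Kl\"uners and G. Malle. \emph{Counting nilpotent Galois extensions}. J. reine angew. Math. 572, 1--26 (2004).

\bibitem[Ko86]{Ko86} R. Kottwitz. \emph{Stable trace formula: elliptic singular terms}. Math. Ann. 275, 365--399 (1986).

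\bibitem[Ko88]{Ko88} R. Kottwitz. \emph{Tamagawa numbers}. Ann. of Math. 127, 629--646 (1988).

\bibitem[Kol07]{Kol07} J. Koll\'ar. \emph{Lectures on resolution of singularities}. Ann. of Math. Studies 166, Princeton University Press (2007).

\bibitem[LR19]{LR19} C. Le Rudulier. \emph{Points alg\'ebriques de hauteur born\'ee sur une surface}. Bull. Soc. Math. France 147 (2019).

\bibitem[Lu25]{Lu25} Y.-D. Lu. \emph{Int\'egrale orbitale pond\'er\'ee via l'induite de Lusztig-Spaltenstein g\'en\'eralis\'ee}. arXiv preprint (April 2025).

\bibitem[MFK94]{MFK94} D. Mumford, J. Fogarty and F. Kirwan. \emph{Geometric invariant theory}. 3rd ed., Springer (1994).

\bibitem[Pe21]{Pe21} E. Peyre. \emph{Beyond heights: slopes and distribution of rational points}. In Arakelov geometry and Diophantine applications, Lecture Notes in Math. 2276, Springer (2021).

\bibitem[Sa81]{Sa81} J.-J. Sansuc. \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}. J. reine angew. Math. 327, 12--80 (1981).

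\bibitem[ShT16]{ShT16} J. Shalika and Yu. Tschinkel. \emph{Height zeta functions of equivariant compactifications of unipotent groups}. Comm. Pure Appl. Math. 69, 693--733 (2016).

\bibitem[ST99]{ST99} M. Strauch and Yu. Tschinkel. \emph{Height zeta functions of toric bundles over flag varieties}. Selecta Math. 5, 325--396 (1999).

\bibitem[STT07]{STT07} J. Shalika, R. Takloo-Bighash and Yu. Tschinkel. \emph{Rational points on compactifications of semi-simple groups}. J. Amer. Math. Soc. 20, 1135--1186 (2007).

\bibitem[TT12]{TT12} S. Tanimoto and Yu. Tschinkel. \emph{Height zeta functions of equivariant compactifications of semi-direct products of algebraic groups}. Contemp. Math. 566, 119--157 (2012).

\end{thebibliography}
\end{document}
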